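\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\F}{\mathbf{F}}
\newcommand{\FP}{\mathbf{FP}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Day's problem for groups of type $\F_n$]{Amenable groups of type $\F_n$ that are not elementary amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{finiteness properties, amenable, elementary amenable, self-similar group, Houghton group, cluster complex}

\begin{abstract}
For every $n$ we construct an amenable group of type $\F_n$ that is not elementary amenable. This settles Day's problem on elementary amenability within each of the classes $\F_n$. More generally, every amenable contracting self-similar group embeds in an amenable group of type $\F_n$. The proof uses complexes that resemble Lodha's cluster complexes, with a Houghton group in the place of Thompson's group $F$.
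\end{abstract}

\maketitle

\section{Introduction}

Write $EG$ for the class of elementary amenable groups, $AG$ for the class of amenable groups, and $NF$ for the class of groups with no nonabelian free subgroup. In 1957 Day \cite{Day} raised the problem of whether the inclusions
\[
EG\subseteq AG\subseteq NF
\]
are equalities. Both are strict, and much later work has gone into finding witnesses with good finiteness properties. For the second inclusion, the first witness is due to Ol'shanskii \cite{Ol} and the first finitely presented one to Ol'shanskii and Sapir \cite{OS}. Lodha \cite{Lodha} then proved that the Lodha--Moore group \cite{LM} is a witness of type $\F_\infty$.

This article concerns the first inclusion. Grigorchuk \cite{Gr84} showed that it is strict by constructing groups of intermediate growth, and in 1998 he found a finitely presented group in $AG\setminus EG$ \cite{Gr98}. His examples lie in the class $SG$ of \emph{subexponentially amenable} groups. This is the closure of the class of groups of subexponential growth under subgroups, quotients, extensions and directed unions. The Basilica group lies outside $SG$ by work of Grigorchuk and \.Zuk \cite{GZ}. Bartholdi and Vir\'ag \cite{BV} proved that it is amenable and embedded it in a finitely presented amenable group. Juschenko and Monod \cite{JM} found finitely generated infinite simple amenable groups, and a finitely presented one is constructed in the recent preprint \cite{OAIsimple}.

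As far as we know, none of these groups has been shown to be of type $\F_3$. For a long time the natural candidate for an example with higher finiteness properties was Thompson's group $F$, which is of type $\F_\infty$ \cite{BG} and is not elementary amenable \cite{CFP}. The recent proof that $F$ is nonamenable \cite{OAIF,KL} removes this candidate and leaves the following question.

\begin{question}\label{q:main}
Given $n\geq 3$, is there an amenable group of type $\F_n$ which is not elementary amenable?
\end{question}

We show that the answer is yes for every $n$. To a self-similar group $U$ and an integer $m\geq 3$ we associate an explicit group of homeomorphisms $G_m(U)$, and we prove the following.

\begin{thm}\label{main}
Let $U$ be a contracting self-similar group and let $m\geq 3$. The group $G=G_m(U)$ contains $U$ and has the following properties.
\begin{enumerate}
\item There is a $K(G,1)$ with finite $(m-1)$-skeleton.
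\item There is a normal subgroup $M$ of $G$ such that $G/M$ is metabelian and $M$ is a directed union of groups of the form $U^k\rtimes\Sym(k)$.
\end{enumerate}
In particular $G$ is of type $\F_{m-1}$, and it belongs to any one of the classes $EG$, $SG$, $AG$ exactly when $U$ does.
\end{thm}

\begin{cor}\label{cor:day}
For every $n\geq 2$, each of the classes $SG\setminus EG$ and $AG\setminus SG$ contains a group that is of type $\F_n$ but not of type $\FP_{n+1}$. The group in $SG\setminus EG$ can be taken to be torsion-by-metabelian and to contain the first Grigorchuk group.
\end{cor}

\begin{cor}\label{cor:bounded}
For every $n$, a group generated by finitely many bounded automata embeds in an amenable group of type $\F_n$.
\end{cor}

Our groups depend on $n$. We do not obtain an example of type $\F_\infty$, and we return to this in the last section.

The scheme of the proof resembles that of \cite{Lodha}, as we explain in Section~2, and we take the term ``cluster'' from there. Several ingredients have a history. The finitely presented groups of \cite{Gr98,BV} are ascending HNN extensions, as are ours. Their endomorphisms are substitutions that lift elements into a subtree, whereas ours goes in the opposite direction and replaces an element by its sections. Nekrashevych \cite{N18} used contraction to the nucleus to prove finite presentability of the overgroups of Higman--Thompson groups associated with contracting groups, and higher finiteness properties of those overgroups are studied in \cite{BM,SZ}. They all contain free subgroups. Our count of cells follows the treatment of permutational wreath products in \cite{BCK,KM}, and it rests on Brown's theorem on Houghton groups \cite{Brown}. Finally, mapping tori whose finiteness properties are better than those of their base play a central role in \cite{OAIBH}, by a different mechanism.

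\section{Proof Strategy}

The Lodha--Moore group is generated by $F$ together with copies $y_s$ of a transducer, each supported on a subinterval. Three features of the complex built in \cite{Lodha} have analogues here.

First, copies with disjoint supports commute, and so they span cubes. The group $F$ moves the supports around so freely that there are finitely many orbits of cells in each dimension, and the stabilizers are again groups of Thompson type. Second, the expansion relation $y_s=x_sy_{s0}y_{s10}^{-1}y_{s11}$ exhibits an edge as a diagonal of a larger cube. The cubes, subdivided so as to contain such diagonals, are called clusters. Third, asphericity is checked on one finite subcomplex at a time, after performing sufficiently many expansions.

Our construction is similar, with the elements of a contracting group $U$ in the role of the transducer. However, an amenable group cannot contain $F$. In our groups the two tasks that $F$ performs, which are to rearrange pieces and to rescale them, are separate.

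Rearranging is done by a Houghton group $H$, which permutes infinitely many pieces of equal size and is elementary amenable. Rescaling is done by a single homeomorphism $t$, which expands all the pieces at once. Since there is no local rescaling, amenability survives. The group $W=U\wr H$ is carried into itself by conjugation by $t$, and $G$ is the resulting ascending HNN extension.

The base $W$ need not be finitely presented. To get around this we replace its classifying space by a much smaller complex $X$, made of clusters whose edges involve only the nucleus of $U$. We do not need $X$ to be aspherical or to have fundamental group $W$. What we use is that expansion preserves $X$ and eventually pushes every finite subcomplex of the classifying space into $X$. It follows that the mapping torus of the expansion map on $X$ is a $K(G,1)$.

Section~3 contains background and the definition of $G$. Clusters are defined in Section~4 and the complex $X$ in Section~5. In Section~6 we count cells, and in Section~7 we prove asphericity. Section~8 deals with amenability and completes the proofs.

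\section{Preliminaries}

All actions are on the left, and $\N$ includes $0$. We use the same symbol for a simplicial set and its geometric realization. All our simplicial sets are countable, so realization commutes with finite products.

\subsection{Finiteness properties}
Call a space \emph{$n$-finite} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. A group $\Gamma$ is of type $\F_n$ if a $K(\Gamma,1)$ is $n$-finite. Type $\F_n$ is preserved by finite direct products and by passing to overgroups of finite index. It implies the homological property $\FP_n$, which is inherited by retracts. We refer to \cite{Geo} for these facts and for the rebuilding arguments in the next two lemmas.

\begin{lem}\label{borel}
Let $\Gamma$ act on a CW complex $P$ by permuting its cells, with finitely many orbits of cells in each dimension. Suppose that the stabilizer $S$ of each $q$-cell is of type $\F_n$, and acts on the ball $\mathbb B^q$ so that a characteristic map of the cell is $S$-equivariant. Then the Borel construction $E\Gamma\times_\Gamma P$ is $n$-finite.
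\end{lem}

\begin{proof}
The space $E\Gamma\times_\Gamma P^{(q)}$ is obtained from $E\Gamma\times_\Gamma P^{(q-1)}$ by attaching one pair
\[
(E\Gamma\times_S\mathbb B^q,\ E\Gamma\times_S\partial\mathbb B^q)
\]
for each orbit of $q$-cells. The homotopy type of this pair does not change if we replace $E\Gamma$ by the universal cover of a $K(S,1)$ with finite $n$-skeleton. The pair then becomes a bundle of balls over that $K(S,1)$, together with its boundary. It has one relative cell of dimension $q+j$ for each $j$-cell of the base.

By the gluing lemma and cellular approximation we obtain CW complexes $Z_0\subseteq Z_1\subseteq\cdots$ with compatible homotopy equivalences $Z_q\to E\Gamma\times_\Gamma P^{(q)}$. The cells added at stage $q$ have dimension at least $q$, and finitely many of them have dimension at most $n$. So $\bigcup_q Z_q$ has finite $n$-skeleton and is homotopy equivalent to $E\Gamma\times_\Gamma P$.
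\end{proof}

The \emph{mapping torus} $T(Z,f)$ of a map $f\colon Z\to Z$ is the quotient of $Z\times[0,1]$ by the identifications $(z,1)\sim(f(z),0)$.

\begin{lem}\label{torus}
If $Z$ is $n$-finite, then so is $T(Z,f)$ for every map $f\colon Z\to Z$.
\end{lem}

\begin{proof}
Choose mutually inverse homotopy equivalences $\phi\colon Z\to Z'$ and $\psi\colon Z'\to Z$, where $Z'$ has finite $n$-skeleton. Let $f'$ be a cellular map homotopic to $\phi f\psi$. Then $T(Z,f)\simeq T(Z',f')$. The latter has a cell $e$ and a cell $e\times(0,1)$ for each cell $e$ of $Z'$, and no others.
\end{proof}

\subsection{Nerves}
The nerve $B\Gamma$ of a group $\Gamma$ is the simplicial set whose $q$-simplices are the tuples $(\gamma_1,\dots,\gamma_q)$ of elements of $\Gamma$. A face map multiplies two adjacent entries or deletes the first or last entry, and a degeneracy inserts $1$. The nerve has one vertex and is a $K(\Gamma,1)$. The \emph{edges} of $(\gamma_1,\dots,\gamma_q)$ are the products $\gamma_i\gamma_{i+1}\cdots\gamma_j$ with $i\leq j$.

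For a subset $S\subseteq\Gamma$ containing $1$, we write $B(\Gamma,S)$ for the simplicial subset consisting of the simplices all of whose edges lie in $S$.

We take $E\Gamma$ to be the simplicial set of tuples $(\gamma_0,\dots,\gamma_q)$, in which faces delete entries and degeneracies repeat them. It is contractible, and $\Gamma$ acts freely on it by left multiplication.

\subsection{Contracting groups}
Fix an alphabet $A=\{0,\dots,r-1\}$ with $r\geq2$. Let $u$ be an automorphism of the rooted tree of finite words over $A$, which we also regard as a homeomorphism of $A^{\N}$. The \emph{section} of $u$ at a finite word $v$ is the automorphism $u|_v$ determined by
\[
u(v\xi)=u(v)\,u|_v(\xi)\qquad(\xi\in A^{\N}).
\]
A group $U$ of tree automorphisms is \emph{self-similar} if it contains all sections of its elements. It is \emph{contracting} if, in addition, there is a finite set $N\subseteq U$ with the following property.
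\begin{enumerate}
\item[(N1)] For each $u\in U$ there is $k_0$ such that $u|_v\in N$ whenever $|v|\geq k_0$.
\end{enumerate}
The smallest such set is the \emph{nucleus} of $U$; see \cite[\S2.11]{N05}. It consists of the elements that occur as sections of some fixed $u\in U$ at arbitrarily long words. Hence it also satisfies:
\begin{enumerate}
\item[(N2)] $1\in N$, and every section of an element of $N$ lies in $N$.
\end{enumerate}
From now on $U$ is a contracting group and $N$ is its nucleus. By (N1), each element of $U$ is described by a finite amount of data, so $U$ is countable.

\begin{example}\label{grig}
The first Grigorchuk group \cite{Gr80} acts on binary words and is generated by four involutions $a,b,c,d$. The generator $a$ changes the first letter and has trivial sections at $0$ and $1$. The generators $b,c,d$ fix the first letter, and their sections at $0$ and $1$ are $(a,c)$, $(a,d)$ and $(1,b)$ respectively. The group is contracting with nucleus $\{1,a,b,c,d\}$.
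\end{example}

\subsection{Houghton groups}
Fix $m\geq3$ and let $\Omega=\{1,\dots,m\}\times\N$, a union of $m$ rays. The \emph{Houghton group} $H=H_m$ consists of the permutations $h$ of $\Omega$ for which there are integers $\tau_1(h),\dots,\tau_m(h)$ with
\[
h(i,j)=(i,j+\tau_i(h))\qquad\text{for all $i$ and all large $j$.}
\]
The map $\tau=(\tau_1,\dots,\tau_m)\colon H\to\Z^m$ is a homomorphism. Its kernel is the group of finitely supported permutations, so $H$ is elementary amenable.

\begin{thm}[Brown {\cite[\S5]{Brown}}]\label{brown}
For $m\geq3$, the group $H_m$ is of type $\F_{m-1}$ and is not of type $\FP_m$.
\end{thm}

\begin{lem}\label{houghton}
For each $k$, the group $H$ is transitive on $k$-tuples of distinct points of $\Omega$. The pointwise stabilizer of a finite subset of $\Omega$ is isomorphic to $H$.
\end{lem}

\begin{proof}
The first statement holds because $H$ contains every finitely supported permutation. For the second, let $\Sigma\subset\Omega$ be finite. There is a bijection $\Omega\setminus\Sigma\to\Omega$ that preserves each ray and the order on it. It is eventually a translation on each ray, so it conjugates the pointwise stabilizer of $\Sigma$ onto $H$.
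\end{proof}

\subsection{The group $G$}
We work with homeomorphisms of $\Omega\times A^{\N}$, and we call the subsets $\{\omega\}\times A^{\N}$ \emph{pieces}. Let $W$ be the group of homeomorphisms of the form
\[
w(\omega,\xi)=(\bar w(\omega),\,w_\omega(\xi)),
\]
where $\bar w\in H$, each $w_\omega$ lies in $U$, and $w_\omega=1$ for all but finitely many $\omega$. We call the elements $w_\omega$ the \emph{labels} of $w$. Thus
\[
W=L\rtimes H,\qquad L=\bigoplus_{\Omega}U,
\]
where $L$ consists of the elements with $\bar w=1$ and $H$ consists of those with trivial labels.

Define a bijection $\beta\colon\Omega\times A\to\Omega$ and a homeomorphism $t$ of $\Omega\times A^{\N}$ by
\[
\beta((i,j),x)=(i,rj+x),\qquad t(\omega,x\xi)=(\beta(\omega,x),\xi).
\]
So $t$ cuts each piece into $r$ parts and enlarges each part to a whole piece.

\begin{defn}
The group $G=G_m(U)$ is the group generated by $W$ and $t$. The \emph{expansion} of $w\in W$ is $D(w)=twt^{-1}$.
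\end{defn}

\begin{lem}\label{expansion}
The map $D$ is an injective endomorphism of $W$. For $w\in W$ and $k\geq0$, the labels of $D^k(w)$ are exactly the sections $w_\omega|_v$ with $\omega\in\Omega$ and $|v|=k$. Moreover, $\tau(\overline{D(w)})=r\,\tau(\bar w)$.
\end{lem}

\begin{proof}
From the definitions,
\[
D(w)\big(\beta(\omega,x),\xi\big)=\big(\beta(\bar w(\omega),w_\omega(x)),\ w_\omega|_x(\xi)\big).
\]
So $D(w)$ permutes the pieces, and its label at $\beta(\omega,x)$ is $w_\omega|_x$. Only finitely many of these labels are nontrivial.

If $\omega=(i,j)$ with $j$ large, then $w_\omega=1$ and $\bar w(\omega)=(i,j+\tau_i(\bar w))$. In this case $D(w)$ sends the piece indexed by $(i,rj+x)$ to the piece indexed by $(i,rj+x+r\tau_i(\bar w))$. Hence $D(w)\in W$, and the formula for $\tau$ holds. The description of the labels of $D^k(w)$ follows by induction on $k$. Being a conjugation, $D$ is an injective homomorphism.
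\end{proof}

By Lemma \ref{expansion}, the subgroups $t^{-k}Wt^k$ increase with $k$. Let $W_\infty$ be their union.

\begin{lem}\label{hnn}
We have $G=W_\infty\rtimes\langle t\rangle$, with $t$ of infinite order. Consequently $G$ is the ascending HNN extension
\[
\langle\, W,t\mid twt^{-1}=D(w)\text{ for }w\in W\,\rangle .
\]
\end{lem}

\begin{proof}
The element $t$ normalizes $W_\infty$. Give $\Omega\times A^{\N}$ the product of counting measure and the uniform Bernoulli measure. This measure is preserved by $W$, and $t$ multiplies it by $r$. So it is preserved by $W_\infty$, and no nonzero power of $t$ lies in $W_\infty$. This proves the first statement.

Every element of the HNN extension can be written as $t^{-k}wt^{k}t^{l}$ with $w\in W$. If such an element is trivial in $G$, then $l=0$ by the first statement, and hence $w=1$.
\end{proof}

\section{Cluster complexes}

Let $K=B(U,N)$. This complex has a single vertex, which we take as basepoint. It has at most $|N|^q$ simplices of dimension $q$, so it has finitely many cells in each dimension.

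For a finite subset $\Sigma\subset\Omega$, consider the product $K^\Sigma$. If $\Sigma\subseteq\Sigma'$, we include $K^\Sigma$ in $K^{\Sigma'}$ by putting the basepoint in the new coordinates. Define
\[
P=\bigcup_{\Sigma\subset\Omega\text{ finite}}K^\Sigma .
\]
The group $H$ acts on $P$ by permuting coordinates.

\begin{defn}
A \emph{cluster} is a product $\prod_{\omega\in\Sigma}e_\omega\subseteq P$, where $\Sigma\subset\Omega$ is finite and each $e_\omega$ is a cell of $K$ of positive dimension. The set $\Sigma$ is its \emph{support}. The cluster with empty support is the basepoint.
\end{defn}

We use two cell structures on $P$. In the first, the cells are the clusters; this is the product cell structure. In the second, $P$ is regarded as a union of products of simplicial sets. A $q$-simplex is then a family of $q$-simplices of $K$, indexed by $\Omega$, all but finitely many of which are equal to $(1,\dots,1)$. Such a family is the same thing as a $q$-simplex of $BL$ whose edges have all their labels in $N$. Therefore, writing
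\[
\widehat N=\{w\in W\mid w_\omega\in N\text{ for all }\omega\in\Omega\},
\]
we have an $H$-equivariant identification
\begin{equation}\label{eq:P}
P=B(L,\,L\cap\widehat N),
\end{equation}
where $H$ acts on $L$ by conjugation.

The second structure subdivides the first. For instance, a cluster that is a product of $k$ edges is a $k$-cube, and the simplicial structure cuts it along the hyperplanes $x_i=x_j$. As in \cite{Lodha}, the diagonals of these cubes are needed in order to expand. The undivided clusters are what we count.

\begin{example}
For the group of Example \ref{grig}, the complex $K$ is the wedge of the nerves of $\langle a\rangle\cong\Z/2$ and $\langle b,c,d\rangle\cong(\Z/2)^2$. Consider the edge labelled $b$ in the coordinate $\omega$. Its expansion is the diagonal of the square whose sides are labelled $a$ and $c$, in the coordinates $\beta(\omega,0)$ and $\beta(\omega,1)$.
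\end{example}

\section{The complex $X$}

\begin{defn}
We set $X=B(W,\widehat N)$, a subcomplex of $BW$.
\end{defn}

The endomorphism $D$ induces a simplicial map $BW\to BW$, which we also denote by $D$.

\begin{lem}\label{invariant}
We have $D(X)\subseteq X$.
\end{lem}

\begin{proof}
Lemma \ref{expansion} and (N2) give $D(\widehat N)\subseteq\widehat N$. Since $D$ is a homomorphism, the edges of the image of a simplex are the images of its edges.
\end{proof}

The mapping torus $T(X,D)$ will be our classifying space for $G$. The next proposition describes $X$ in terms of clusters.

\begin{prop}\label{bundle}
The complex $X$ is isomorphic to $EH\times_HP$.
\end{prop}

\begin{proof}
Define a map $\Phi\colon EH\times BL\to BW$ on $q$-simplices by
\[
\Phi\big((h_0,\dots,h_q),(l_1,\dots,l_q)\big)
=\big(h_0^{-1}l_1h_1,\ h_1^{-1}l_2h_2,\ \dots,\ h_{q-1}^{-1}l_qh_q\big).
\]
The edges of the simplex on the right are the elements
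\begin{equation}\label{eq:edges}
h_{i-1}^{-1}\,(l_il_{i+1}\cdots l_j)\,h_j\qquad(1\leq i\leq j\leq q).
\end{equation}
In particular $\Phi$ commutes with faces and degeneracies. It is constant on the orbits of the diagonal action of $H$, in which $h$ sends $h_i$ to $hh_i$ and $l_i$ to $hl_ih^{-1}$.

Each orbit has exactly one representative with $h_0=1$. A simplex $(w_1,\dots,w_q)$ of $BW$ has exactly one preimage with $h_0=1$, namely
\[
h_i=\bar w_1\cdots\bar w_i,\qquad l_i=h_{i-1}w_ih_i^{-1}.
\]
So $\Phi$ induces an isomorphism $EH\times_HBL\to BW$.

For $h,h'\in H$ and $l\in L$, the label of $h^{-1}lh'$ at $\omega$ is $l_{h'(\omega)}$. Hence $h^{-1}lh'\in\widehat N$ if and only if $l\in\widehat N$. By \eqref{eq:edges} and \eqref{eq:P}, it follows that $\Phi^{-1}(X)=EH\times P$.
\end{proof}

\section{The action of $H$ on clusters}

\begin{lem}\label{orbits}
The group $H$ has finitely many orbits of clusters in each dimension.
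\end{lem}

\begin{proof}
Every factor of a cluster has positive dimension. So a cluster of dimension $q$ has at most $q$ points in its support, and its factors are cells of the finite complex $K^{(q)}$. By Lemma \ref{houghton}, we can move its support into a fixed subset of $\Omega$ with $q$ elements. Only finitely many clusters of dimension $q$ are supported in that subset.
\end{proof}

\begin{lem}\label{stabilizers}
The stabilizer in $H$ of each cluster is of type $\F_{m-1}$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the support of the cluster. The stabilizer preserves $\Sigma$ and contains the pointwise stabilizer of $\Sigma$, which therefore has finite index in it. The pointwise stabilizer is of type $\F_{m-1}$ by Lemma \ref{houghton} and Theorem \ref{brown}.
\end{proof}

\begin{prop}\label{finite}
The space $T(X,D)$ is $(m-1)$-finite.
\end{prop}

\begin{proof}
Give $P$ the cell structure whose cells are the clusters. A cluster has a characteristic map defined on a product of simplices. Its stabilizer acts on this product by permuting the factors, and the characteristic map is equivariant. By Lemmas \ref{orbits} and \ref{stabilizers}, the hypotheses of Lemma \ref{borel} hold with $n=m-1$. So $EH\times_HP$ is $(m-1)$-finite. By Proposition \ref{bundle} the same is true of $X$, and Lemma \ref{torus} finishes the proof.
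\end{proof}

\section{The mapping torus is aspherical}

The contraction property (N1) enters through the following lemma.

\begin{lem}\label{absorb}
For every finite subcomplex $Z$ of $BW$ there is $k\geq0$ such that $D^k(Z)\subseteq X$.
\end{lem}

\begin{proof}
The simplices of $Z$ have finitely many edges in total, and each of these is an element of $W$ with finitely many nontrivial labels. By (N1) there is $k$ such that the sections of all these labels at words of length $k$ lie in $N$. The sections of a trivial label are trivial, so they lie in $N$ too. By Lemma \ref{expansion}, the map $D^k$ sends every edge of $Z$ into $\widehat N$. So it sends every simplex of $Z$ into $X$.
\end{proof}

\begin{prop}\label{aspherical}
The space $T(X,D)$ is a $K(G,1)$.
\end{prop}

\begin{proof}
Let $Z$ be either $X$ or $BW$, based at its unique vertex, which is fixed by $D$. The mapping torus $T(Z,D)$ maps to the circle. The corresponding infinite cyclic cover $\widetilde T(Z,D)$ is a doubly infinite chain of mapping cylinders of $D$. It is the increasing union of the finite chains, and each finite chain deformation retracts onto its last copy of $Z$. Therefore the cover is connected, and for $i\geq1$ we have
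\begin{equation}\label{eq:limit}
\pi_i\big(\widetilde T(Z,D)\big)=\varinjlim\big(\pi_i(Z)\xrightarrow{D_*}\pi_i(Z)\xrightarrow{D_*}\cdots\big).
\end{equation}

For $Z=BW$, these groups vanish when $i\geq2$. So $T(BW,D)$ is aspherical. By van Kampen's theorem and Lemma \ref{hnn}, its fundamental group is $G$.

We claim that the inclusion $X\subseteq BW$ induces isomorphisms of the groups \eqref{eq:limit}. A based map $S^i\to BW$ has its image in a finite subcomplex. By Lemma \ref{absorb}, some power of $D$ carries it into $X$. This proves surjectivity.

For injectivity, suppose that a based map $f\colon S^i\to X$ represents the trivial element of the direct limit for $BW$. Then $D^jf$ is nullhomotopic in $BW$ for some $j$. A nullhomotopy has its image in a finite subcomplex, which some $D^k$ carries into $X$. So $D^{k+j}f$ is nullhomotopic in $X$, and $f$ represents the trivial element of the direct limit for $X$. This proves the claim.

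The inclusion $T(X,D)\subseteq T(BW,D)$ is compatible with the maps to the circle, and by the claim it induces a weak equivalence of the infinite cyclic covers. So it induces isomorphisms on $\pi_i$ for $i\geq2$, and also on $\pi_1$ by the five lemma. Both spaces are CW complexes, so the inclusion is a homotopy equivalence.
\end{proof}

\section{Amenability}

\begin{proof}[Proof of Theorem \ref{main}]
The group $U$ embeds in $G$ as the subgroup of $L$ supported on a single piece. Part (1) follows from Propositions \ref{finite} and \ref{aspherical}.

For part (2), let $W_0$ be the kernel of the homomorphism $W\to\Z^m$ given by $w\mapsto\tau(\bar w)$. It consists of the elements of $W$ supported on finitely many pieces. So it is the directed union of the groups $U^\Sigma\rtimes\Sym(\Sigma)$, with $\Sigma\subset\Omega$ finite. By Lemma \ref{expansion} we have $D(W_0)\subseteq W_0$, and hence
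\[
M=\bigcup_{k\geq0}t^{-k}W_0t^k
\]
is an increasing union. Thus $M$ is a directed union of groups of the required form.

The subgroup $M$ is normalized by $t$. For each $k$, the group $t^{-k}W_0t^k$ is normal in $t^{-k}Wt^k$ with abelian quotient. So $M$ is normal in $W_\infty$, and $W_\infty/M$ is abelian. By Lemma \ref{hnn}, the subgroup $M$ is normal in $G$, and $G/M$ is an extension of an abelian group by $\Z$. This proves (2).

Each of the classes $EG$, $SG$ and $AG$ contains the finite groups and the abelian groups, and is closed under subgroups, extensions and directed unions. By (2), if $U$ belongs to one of them then so does $G$. The converse holds because $U\leq G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:day}]
The first Grigorchuk group $U_1$ is a finitely generated infinite torsion group \cite{Gr80} of subexponential growth \cite{Gr84}. Torsion groups in $EG$ are locally finite \cite{Chou}, so $U_1\in SG\setminus EG$. The Basilica group $U_2$ is contracting and is not in $SG$ \cite{GZ}, and it is amenable \cite{BV}.

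By Theorem \ref{main}, the groups $G_{n+1}(U_1)$ and $G_{n+1}(U_2)$ are of type $\F_n$, and they lie in $SG\setminus EG$ and $AG\setminus SG$ respectively. This already answers Question \ref{q:main}.

Now consider the groups
\[
G_{n+1}(U_i)\times H_{n+1},\qquad i=1,2.
\]
They lie in the same classes, since $H_{n+1}\in EG$. By Theorem \ref{brown} they are of type $\F_n$. They retract onto $H_{n+1}$, so by the same theorem they are not of type $\FP_{n+1}$.

For $i=1$, the subgroup $M$ of Theorem \ref{main} is a torsion group, because each $U_1^k\rtimes\Sym(k)$ is. The product of $M$ with the group of finitely supported permutations in $H_{n+1}$ is then a normal torsion subgroup with metabelian quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounded}]
Adding all the states of the given automata to the generating set, we obtain a self-similar overgroup $U$ generated by finitely many bounded automata. Such a group is contracting, by a theorem of Bondarenko and Nekrashevych \cite[\S3.9]{N05}. It is amenable, by a theorem of Bartholdi, Kaimanovich and Nekrashevych \cite{BKN}. By Theorem \ref{main}, any $G_m(U)$ with $m\geq\max(3,n+1)$ is an overgroup of the required kind.
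\end{proof}

\section{A question}

Lodha's theorem provides one group that separates $AG$ from $NF$ and is of type $\F_n$ for all $n$ at once. For the inclusion of $EG$ in $AG$, we have to leave the corresponding problem open.

\begin{question}
Is there an amenable group of type $\F_\infty$ which is not elementary amenable?
\end{question}

The only source of the bound $m-1$ in our argument is Theorem \ref{brown}. This bound cannot simply be removed from Theorem \ref{main}. When $U$ is trivial, the group $G_m(U)$ is elementary amenable and has finite subgroups of unbounded order, so it is not of type $\FP_\infty$ by a theorem of Kropholler \cite{Kr}. An example of type $\F_\infty$ along the present lines would therefore seem to require that the pieces be rearranged by a group which is itself not elementary amenable.

\end{document}
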